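\documentclass[12pt,reqno]{amsart}
\usepackage{geometry,amssymb,mathrsfs,bm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\eps}{\epsilon}
\newcommand{\bk}{\bar\kappa}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathscr{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\negl}{O(\epsilon^{\infty})}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-reversible Diffusions in a Random Landscape]{Non-reversible Metastable Diffusions in a Random Landscape: a Universal Eyring--Kramers Law and its Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

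\begin{abstract}
We study a planar non-reversible diffusion with Gibbs invariant measure at temperature $\eps$, whose potential interpolates independent random heights on the triangular lattice. The strength $\kappa$ of the non-reversible drift may diverge as $\eps\to0$. We prove an Eyring--Kramers law for the effective diffusivity. Its prefactor $\sqrt{1+\kappa^2}$ depends neither on the law of the heights nor on the interpolation. For every small $\eta>0$, the result holds for $\eps^{-\eta}\le\kappa\le\eps^{-10/3+\eta}$, and down to $\kappa=0$ if the heights have a symmetric law. The exponent $10/3$ is optimal. This establishes, for this model, the universal prefactor predicted by Polyakov and Shklovskii. The proof combines planar duality, near-critical percolation and a resampling argument.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This article is concerned with the diffusion
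\begin{equation}\label{sde}
d\bm{x}_\eps(t)=-(\nabla U+\bm{\ell})(\bm{x}_\eps(t))\,dt+\sqrt{2\eps}\,d\bm{w}_t\;,\qquad \nabla U\cdot\bm{\ell}\equiv0\;,\quad\nabla\cdot\bm{\ell}\equiv0\;.
\end{equation}
The field $\bm{\ell}$ preserves the Gibbs weight $e^{-U/\eps}$, and one adds it in order to travel faster between the wells of $U$ \cite{HHS}. Lee and Seo \cite{LS1,LS2} computed the gain for a fixed $\bm\ell$ and a Morse potential with finitely many wells. They showed that the motion among the deepest wells converges to a reversible Markov chain, whose rates are built from explicit Eyring--Kramers constants. These constants typically grow linearly when $\bm\ell$ is multiplied by a large number $\kappa$.

This raises two questions. Is there still a sharp formula in a rugged landscape, where the number of wells and saddles taking part in a displacement diverges as $\eps\to0$? And how large can $\kappa$ be before the linear gain is lost? We answer both for a class of planar random landscapes.

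\subsubsection*{Main contribution of the article}
Let $U$ interpolate i.i.d.\ heights on the triangular lattice. Let $\bm\ell=\kappa J\nabla U$, where $J$ is the rotation by $\pi/2$. With infinitely many wells, the natural measure of speed is the effective diffusivity $D_{\eps,\kappa}$. We prove that
\begin{equation}\label{EK}
D_{\eps,\kappa}=[1+o_\eps(1)]\,\frac{\eps}{Z_\eps}\,\sqrt{1+\kappa^2}\;e^{-H/\eps}\;,
\end{equation}
where $H$ is the percolation threshold of the sublevel sets of $U$, and $Z_\eps$ is the partition function per unit area. Formula \eqref{EK} holds for $\kappa=\eps^{-q}$ with $0<q<10/3$, and it fails for $q>10/3$. For symmetrically distributed heights it also holds for bounded $\kappa$. No information on the shape of the saddles enters it.

The exponent has a simple heuristic explanation. The wells that matter are the large components of $\{U<H-\eps\}$. They are fractal, with diameter $\eps^{-4/3}$ and perimeter $\eps^{-7/3}$. A particle that has crossed a saddle travels a distance $\kappa\eps$ along a level line before it sinks into the well. It forgets where it entered when $\kappa\eps\ll\eps^{-7/3}$. For a fixed finite landscape, the same reasoning would stop at $\kappa\sim\eps^{-1}$.

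\subsubsection*{Previous results}
For finitely many wells, sharp asymptotics are due to \cite{BEGK} in the reversible case and to \cite{LMS,LM,LS1,LS2} in the non-reversible case. Later work treats non-Gibbsian drifts \cite{LMN}, the underdamped dynamics \cite{LRS}, and limit chains with countably many states \cite{KL}. For reversible diffusions in a random potential, the exponential order in \eqref{EK} is given by the critical path analysis of \cite{AHL}; see \cite{Ko} for rigorous results. If $\kappa=0$ and the heights are symmetric, \eqref{EK} is exact, by the duality of Keller \cite{Kel} and Dykhne \cite{Dy}.

The equation behind \eqref{sde} also describes activated transport in the quantum Hall effect. In that setting, Polyakov and Shklovskii \cite{PS} predicted a universal prefactor. They viewed the wells as reservoirs joined by ballistic contacts and applied duality to the resulting network. This picture, and the heuristic above, come from their work and from \cite{FS,SH}. We know of no earlier proof of \eqref{EK} in a random landscape with $\kappa\neq0$. For stronger drifts one expects the convective regime reviewed in \cite{Is}, which Fannjiang and Papanicolaou \cite{FP} analyzed under percolation hypotheses. We enter that regime only to show that $10/3$ is optimal.

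\subsubsection*{Outline of the proof}
For symmetric heights, duality gives $\sigma^2+\tau^2=1+\kappa^2$, where $\sigma$ and $\tau$ are the symmetric and antisymmetric parts of the homogenized matrix. Formula \eqref{EK} then amounts to $\tau\ll\sigma$. This is the counterpart of the reversibility of the limit chain in \cite{LS2}.

We show that the energy of a harmonic function decays exponentially along the boundary of a large well. As a result, almost every small region lies inside a contour that communicates with at most two wells. Such a region contributes nothing to $\tau$. For large $\kappa$, its conductance is also insensitive to the shape of the saddle, so the law of the heights can be changed one region at a time, as in Lindeberg's method. The remaining difficulty is that the energy could concentrate on the rare exceptional regions, since the ellipticity ratio is $e^{C/\eps}$. We exclude this by resampling.

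\section{Model}\label{sec2}

\subsubsection*{Random potential}
Let $\T$ be the triangular lattice with edges of length one. Let $\|\cdot\|$ be the norm whose unit ball is the hexagon spanned by the neighbors of $0$. Write $\Lambda(z,r)=\{x:\|x-z\|\le r\}$ and $\Lambda(r)=\Lambda(0,r)$.

Fix a continuous function $\varphi:\R^2\to[0,1]$ that vanishes for $\|x\|\ge1$, is invariant under rotation by $\pi/3$, and satisfies $\sum_{y\in\T}\varphi(\cdot-y)\equiv1$. We assume that $\varphi$ is $C^2$ on each closed triangle and that, for some $p\ge1$,
\begin{equation}\label{phi}
|\nabla^j\varphi(x)|\le C\dist(x,\T)^{p-j}\quad(j=1,2)\;,\qquad-\frac{d}{d\xi}\varphi(\xi y)\ge c\min\{\xi,1-\xi\}^{p-1}
\end{equation}
for $0<\xi<1$ and every neighbor $y$ of $0$. The piecewise linear hat function is an example, with $p=1$. For smoother examples, write $\Lambda(1)=\{|l_1|,|l_2|,|l_3|\le1\}$ with linear forms $l_i$, and divide $\prod_i(1-l_i^2)_+^k$ by the sum of its translates. The result is of class $C^{k-1}$, with $p=2k$.

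Let $\nu$ be a probability measure on a compact interval, with a positive Lipschitz density there. Let $H$ be its median. Given independent heights $(\omega_y)_{y\in\T}$ with law $\nu$, set
\[
U(x)=\sum_{y\in\T}\omega_y\,\varphi(x-y)\;.
\]
Then $U$ is bounded and Lipschitz, and it is monotone along each edge. On each triangle it is a convex combination of the three heights. The connectivity of its level sets is thus that of site percolation on $\T$, with threshold $H$.

\subsubsection*{Generator and effective diffusivity}
From now on $\bm\ell=\kappa J\nabla U$. The generator of \eqref{sde} is $\eps s^{-1}\nabla\cdot(a\nabla)$, where
\[
s=e^{-(U-H)/\eps}\;,\qquad a=s\,(I-\kappa J)\;.
\]
For a field that is stationary under lattice translations, $\langle\cdot\rangle$ denotes the expectation of its average over a period cell. Put $Z_\eps=\langle e^{-U/\eps}\rangle$ and $\bk=\sqrt{1+\kappa^2}$.

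We recall some standard facts of homogenization \cite{JKO}. For each $e\in\R^2$ there is a unique stationary, square integrable gradient field $\nabla u$ with $\langle\nabla u\rangle=e$ and $\nabla\cdot(a\nabla u)=0$. We call $e$ the slope of $u$. The homogenized matrix is defined by $\bar ae=\langle a\nabla u\rangle$, and that of the transpose $a^\dagger$ is $\bar a^\dagger$. The mean of the scalar product of a stationary gradient and a stationary divergence-free field is the scalar product of their means.

Since $\bar a$ commutes with the rotation by $\pi/3$, it has the form
\[
\bar a=\sigma I-\tau J\;,\qquad\text{and}\qquad\sigma=\langle s|\nabla u|^2\rangle\quad\text{if }|e|=1\;.
\]
For almost every $U$, the vector $t^{-1/2}\bm x_\eps(t)$ converges in law as $t\to\infty$ to a centered Gaussian vector with covariance $2D_{\eps,\kappa}I$ (see \cite{Os}), where
\begin{equation}\label{Dsig}
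D_{\eps,\kappa}=\frac{\eps\,\sigma}{\langle s\rangle}=\frac{\eps}{Z_\eps}\,\sigma\,e^{-H/\eps}\;.
\end{equation}

\section{Main Results}\label{sec3}

Fix $\eta\in(0,1)$. The following Eyring--Kramers law is the main result of the article.

\begin{thm}\label{main}
Suppose that one of the following holds:
\begin{enumerate}
\item $\eps^{-\eta}\le\kappa\le\eps^{-10/3+\eta}$;
\item $\nu$ is symmetric about $H$ and $0\le\kappa\le\eps^{-10/3+\eta}$.
\end{enumerate}
Then, as $\eps\to0$ and uniformly in $\kappa$,
\[
D_{\eps,\kappa}=\big[1+O(\eps^{\eta/40})\big]\,\frac{\eps}{Z_\eps}\,\sqrt{1+\kappa^2}\;e^{-H/\eps}\;.
\]
\end{thm}

The exponent $10/3$ cannot be improved.

\begin{thm}\label{opt}
For all small $\eps$ and all $\kappa\ge\eps^{-10/3-\eta}$,
\[
D_{\eps,\kappa}\le\eps^{\eta/5}\,\frac{\eps}{Z_\eps}\,\sqrt{1+\kappa^2}\;e^{-H/\eps}\;.
\]
\end{thm}

For Morse potentials and $\kappa\ll\eps^{-1}$, a much simpler version of the argument works, and it needs neither a lattice nor independence.

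\begin{thm}\label{morse}
Let $U$ be any stationary ergodic potential on $\R^2$ whose law is invariant under $U\mapsto-U$ and under a rotation different from $\pm I$. Assume that $\|U\|_{C^3}\le C$ and $|\nabla U|+|\det\nabla^2U|\ge c$ for deterministic constants $C,c>0$. Then \eqref{EK} holds with $H=0$, uniformly for $0\le\kappa\le\eps^{-1+\eta}$.
\end{thm}

\subsubsection*{Connection to the Eyring--Kramers constants}
At a saddle with Hessian eigenvalues $-\lambda_1<0<\lambda_2$, the constant of \cite{LS1,LS2} is $\mu/(2\pi\sqrt{\lambda_1\lambda_2})$, where $\mu>0$ solves
\[
\mu^2+(\lambda_2-\lambda_1)\mu=(1+\kappa^2)\lambda_1\lambda_2\;.
\]
Thus $\mu/\sqrt{\lambda_1\lambda_2}$ equals $\sqrt{1+\kappa^2}$ if $\lambda_1=\lambda_2$, and it is always asymptotic to $\kappa$ as $\kappa\to\infty$. Theorem \ref{main} says that the whole landscape conducts like a single symmetric saddle at height $H$.

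\subsubsection*{Scope}
Our statements concern the effective diffusivity, and we do not prove convergence of paths to a limit chain. For asymmetric $\nu$ and bounded $\kappa$, we expect the prefactor to depend on $\nu$ and $\varphi$. That case is not treated here, and neither is the window $\kappa=\eps^{-10/3+o(1)}$.

\section{Proof Based on Duality}\label{sec4}

\begin{notation}
We assume that $H=0$ and that $\eps$ is small. Until Section \ref{sec8} we also assume $|\kappa|\le\eps^{-10/3+\eta}$. The constants $C,c>0$ do not depend on $\eps$ or $\kappa$. A quantity is \emph{negligible}, written $\negl$, if it is $O(\eps^k)$ for every $k$, uniformly in all other data. For $x,y\in\R^2$ we write $x\wedge y=Jx\cdot y$. Closed curves are oriented counterclockwise.
\end{notation}

\subsection{Conjugate functions}
If $\nabla\cdot(a\nabla u)=0$ in a simply connected domain, there is a function $v$ with
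\begin{equation}\label{conj}
\nabla v=Ja\nabla u=s\,(\kappa I+J)\nabla u\;.
\end{equation}
We call the pair $(u,v)$ a \emph{solution}. For every $f$,
\begin{equation}\label{wedge}
\nabla f\wedge\nabla v=\nabla f\cdot a\nabla u=s\,\nabla f\cdot\nabla u+\kappa s\,\nabla f\wedge\nabla u\;.
\end{equation}
Define $G=\sqrt s\,|\nabla u|=|\nabla v|/(\bk\sqrt s)$. By Stokes' theorem, the \emph{energy} in a Jordan domain $\Omega$ is
\[
\En(\Omega):=\int_\Omega G^2=\oint_{\partial\Omega}u\,dv\;.
\]
By \eqref{conj}, the pair $(v/\bk,-\bk u)$ is a solution for $(-U,-\kappa)$, with the same $G$. We refer to this symmetry as \emph{duality}.

Both $u$ and $v$ satisfy an equation $\Delta f=\bm b\cdot\nabla f$ with $|\bm b|\le C\bk/\eps\le\eps^{-5}$. So they are $C^1$ and obey the maximum principle. Interior estimates on the disc $B$ of radius $\eps^5$ around $x$ give
\begin{equation}\label{int}
G(x)^2\le C\eps^{-10}\En(B)\;,\qquad|\nabla f(x)|\le C\eps^{-5}\osc_Bf\quad(f=u,v)\;.
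\end{equation}

\begin{lem}\label{dual}
Let $u_1,u_2$ have slopes $e_1,e_2$. Then $\tau=\kappa\langle s\,\nabla u_1\wedge\nabla u_2\rangle$. If $U$ and $-U$ have the same law, then $\sigma^2+\tau^2=\bk^2$.
\end{lem}

\begin{proof}
We have $2\tau=e_1\cdot\bar ae_2-e_2\cdot\bar ae_1=\langle\nabla u_1\cdot a\nabla u_2-\nabla u_2\cdot a\nabla u_1\rangle$, so \eqref{wedge} gives the first claim. The second is Dykhne's argument \cite{Dy}. The field $a^*=s^{-1}(I+\kappa J)$ has the law of $a^\dagger$. If $u$ has slope $e$, then $v$ has slope $J\bar ae$, and $a^*\nabla v=\bk^2J\nabla u$ is divergence-free. Hence $\bar a^\dagger J\bar ae=\bk^2Je$.
\end{proof}

\subsection{Proof of Theorem \ref{morse}}
We begin with this proof because it shows the mechanism without any percolation.

\begin{proof}[Proof of Theorem \ref{morse}]
Let $\mathscr A=\Delta-\kappa\eps^{-1}J\nabla U\cdot\nabla$ and $\bm G=\sqrt s\,\nabla u$. Differentiating the equation for $u$ gives
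\[
\mathscr A\bm G=\frac{|\nabla U|^2}{4\eps^2}\,\bm G+O(\bk/\eps)\,|\bm G|\;.
\]
Consider a disc of fixed radius, centered at $x_0$, on which $|\nabla U|\ge c$. There $\mathscr A(G^2)\ge c'\eps^{-2}G^2$, while $\exp(\eps^{-\eta/2}|x-x_0|^2)$ satisfies the reverse inequality. By comparison and \eqref{int}, $G(x_0)^2$ is negligible relative to the energy within distance one of $x_0$.

The critical points are uniformly separated. By the Morse lemma, each is surrounded, at a distance bounded above and below, by a curve of bounded length through points $x_1,x_2,x_3,x_4$, along which $U$ is nondecreasing from each of $x_1,x_3$ to each of $x_2,x_4$. At an extremum we take a level curve. If $U(y')\le U(y)$, then $|\nabla u(y')|\,|\nabla v(y)|\le\bk\,G(y')G(y)$. The energy inside the curve is therefore
\[
\oint u\,dv=[u(x_1)-u(x_3)]\,[v(x_2)-v(x_4)]+O(\bk\sup G^2)\;,
\]
with the supremum taken on the curve.

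Rotating the pair $(u_1,u_2)$ does not change $\nabla u_1\wedge\nabla u_2$. So we may assume $u_1(x_1)=u_1(x_3)$, and then the energy of $u_1$ inside the curve is negligible relative to the nearby energy. By the Cauchy--Schwarz inequality, so is the integral of $\kappa s|\nabla u_1\wedge\nabla u_2|$ there. Averaging gives $\tau=\negl\sigma$. Lemma \ref{dual} and \eqref{Dsig} complete the proof.
\end{proof}

\subsection{Reduction of Theorem \ref{main} to two propositions}\label{sec43}
Set $\gamma=\eta/20$ and $\delta=\gamma/2000$. We use the scales
\begin{equation}\label{scales}
R\asymp\eps^{-4/3+\gamma}\;\ll\;R'=\eps^{-4/3+4\delta}\;\ll\;n\asymp\eps^{-4/3-\delta}\;,
\end{equation}
where $R$ and $n$ are multiples of $4$.

Write $\omega_y=F(\zeta_y)$, where the \emph{labels} $\zeta_y$ are independent and uniform on $[-1,1]$, and $F$ is increasing. Let $F_0(\zeta)=F'(0)\zeta$. By the assumptions on $\nu$,
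\begin{equation}\label{F}
c\le F(\zeta)/\zeta\le C\;,\qquad|F(\zeta)-F_0(\zeta)|\le C\zeta^2\;.
\end{equation}
A \emph{medium} is a potential with heights $F_y(\zeta_y)$, where each \emph{type} $F_y$ is $F$ or $F_0$, together with either sign of $\kappa$.

We work on the torus $\mathsf T=\R^2/L\T$, where $L$ is a multiple of $R$ that tends to infinity at fixed $\eps$. Tile $\mathsf T$ by translates of a half-open period cell $Q\subset\Lambda(R/2)$ of the lattice $(R/4)\T$. Fix $t\in[0,1]$. Independently of everything else, give the sites of each cell the type $F$ with probability $t$, and the type $F_0$ otherwise. Let $\bar a_L$ be the effective matrix of this periodic medium, and put
\[
\Sigma(t)=\EE[\tr\bar a_L]\;.
\]
For $t\in\{0,1\}$, the matrix $\EE[\bar a_L]$ converges as $L\to\infty$ to the homogenized matrix for the corresponding law of heights \cite{BP}.

Let $u_1,u_2$ now be the solutions with periodic gradients and slopes $e_1,e_2$. Let $\En^{\rm tot}$ be the sum of their energies and of the energies of their two analogues for $a^\dagger$. By stationarity, $\EE[\En^{\rm tot}(Q)]=2|Q|\,\Sigma(t)$, and the same holds for every cell. Define three random variables:
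\begin{itemize}
\item $X_0$ is the larger of the two values of $\En^{\rm tot}(\Lambda(8n))$ obtained by giving $Q$ the type $F$ or $F_0$;
\item $X_1=\kappa\int_Qs\,\nabla u_1\wedge\nabla u_2$;
\item $X_2$ is the increment of $|\mathsf T|\tr\bar a_L$ when the type of $Q$ changes from $F_0$ to $F$.
\end{itemize}

The variable $X_2$ is a contour integral. Let $a$ and $a'$ be the coefficients when $Q$ has type $F$ and $F_0$, respectively. Let $(u_k,v_k)$ and $(u_k',v_k')$ be the solutions of slope $e_k$ for $a$ and $(a')^\dagger$. By \eqref{wedge}, for any Jordan curve $\Gamma$ surrounding $\Lambda(R)$,
\begin{equation}\label{X2}
X_2=\sum_{k=1}^2\int_{\mathsf T}\nabla u_k'\cdot(a-a')\nabla u_k=\sum_{k=1}^2\oint_\Gamma(u_k'\,dv_k-u_k\,dv_k')\;.
\end{equation}

\begin{prop}\label{local}
There is an event $\mathcal S$, determined by the labels in $\Lambda(8n)$, with $\PP[\mathcal S^c]\le C\eps^{11\gamma/4-11\delta}$ and the following property. On $\mathcal S$ we have $|X_1|\le\negl X_0$. If $\kappa\ge\eps^{-\eta}$, then also $|X_2|\le C\eps^{3\gamma}X_0$ on $\mathcal S$.
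\end{prop}

The second proposition says that the energy does not concentrate on rare local events.

\begin{prop}\label{decouple}
For every event $\mathcal A$ determined by the labels in $\Lambda(8n)$,
\[
\EE\big[\mathbf 1_{\mathcal A}\,(X_0+|X_1|+|X_2|)\big]\le\big(\eps^{-300\delta}\,\PP[\mathcal A]+\negl\big)\,n^2\,\Sigma(t)+o_L(1)\;,
\]
where $o_L(1)\to0$ as $L\to\infty$, uniformly in $t$.
\end{prop}

These propositions are proved in Sections \ref{sec5}--\ref{sec7}. We first deduce the main theorem from them.

\begin{proof}[Proof of Theorem \ref{main}]
Use Proposition \ref{local} on $\mathcal S$, and apply Proposition \ref{decouple} to the sure event and to $\mathcal S^c$. Since $n^2/|Q|\le C\eps^{-2\gamma-2\delta}$ and $3\gamma/4-313\delta>\gamma/2$, we obtain
\begin{equation}\label{Xi}
|Q|^{-1}\,\EE|X_i|\le\eps^{\gamma/2}\,\Sigma(t)+o_L(1)
\end{equation}
for $i=1$, and also for $i=2$ if $\kappa\ge\eps^{-\eta}$.

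In case (2), take $t=1$. As in Lemma \ref{dual}, $|Q|^{-1}\EE[X_1]$ is the antisymmetric coefficient of $\EE[\bar a_L]$, so it converges to $\tau$. Thus $|\tau|\le2\eps^{\gamma/2}\sigma$, and Lemma \ref{dual} gives $\sigma=[1+O(\eps^\gamma)]\,\bk$.

In case (1), differentiation in $t$ and stationarity give $\Sigma'(t)=|Q|^{-1}\EE[X_2]$. By \eqref{Xi} and Gronwall's inequality, the values of $\sigma$ for $F$ and for $F_0$ have ratio $1+O(\eps^{\gamma/2})$. Case (2) applies to $F_0$. In both cases the theorem now follows from \eqref{Dsig}.
\end{proof}

\section{Analysis of the Landscape}\label{sec5}

This section concerns only the labels.

\subsection{Results from percolation theory}
In the \emph{$t$-coloring}, a site is blue if its label is at most $t$, and red otherwise. An \emph{interface} is a sequence of distinct edges whose endpoints have different colors in the $0$-coloring, consecutive edges being sides of a common triangle. Let $\mathfrak a_2=1/4$, $\mathfrak a_4=5/4$ and $\mathfrak a_6=35/12$. The following statements hold for every small $\theta>0$.

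\begin{itemize}
\item[(P1)] Let $1\le r\le r'\le|t|^{-4/3+\theta}$ and $j\in\{2,4,6\}$. In the $t$-coloring, $\Lambda(r')\setminus\Lambda(r)$ is crossed by $j$ disjoint paths (arms) of alternating colors with probability at most $C(r/r')^{\mathfrak a_j-\theta}$. If $t\le0$, it is crossed by a blue path inside a given lattice half-plane through $0$ with probability at most $C(r/r')^{1/3-\theta}$.
\item[(P2)] For $0<t<1/2$, a path of sites with labels larger than $t$ leads from $\Lambda(r+1)$ out of $\Lambda(1.1r)$ with probability at most $C\exp(-c\,r\,t^{4/3+\theta})$.
\item[(P3)] Fix $\lambda$. With probability tending to one as $r\to\infty$, every interface in $\Lambda(\lambda r)$ of diameter at least $r$ has at least $r^{7/4-\theta}$ edges.
\end{itemize}

Statements (P1) and (P2) combine the exponents of Smirnov and Werner \cite{SW} with Kesten's near-critical theory \cite{Kes}; see \cite[Sections 4--7]{No}.

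Statement (P3) follows from \cite[Theorem 1.4]{HLS}. That theorem concerns the exploration path between two marked boundary points of a smooth Jordan domain, at mesh $1/r$. When run at a suitable speed of $r^{7/4+o(1)}$ edges per unit time, this path converges in law, uniformly, to a continuous curve. Hence, with high probability, its pieces with at most $r^{7/4-\theta}$ edges have diameter $o(r)$ in lattice units. An interface that crosses the domain from one marked arc to the other is a piece of the exploration path. Finally, every interface as in (P3) crosses in this way one of a bounded number of flat ellipses of size of order $r$, marked at the ends of their major axes.

\subsection{Regular annuli}\label{sec52}
In this subsection $h\in(0,1/2)$ is arbitrary and $\delta>0$ is any small constant. A site is \emph{low} if its label is less than $-h$, \emph{high} if its label exceeds $h$, and \emph{marginal} otherwise. An edge is \emph{steep} if one endpoint has label at most $-1/2$ and the other has label at least $1/2$. A \emph{circuit} is a simple closed lattice path. It is \emph{clean} if it has no marginal site. The edges of a clean circuit that join a low site to a high site are its \emph{switches}.

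Fix an integer $\lambda\ge10$. Let $A(z,r)$ be the set of sites $x$ with $r<\|x-z\|\le\lambda r$. A connected set or an interface in $A(z,r)$ is \emph{crossing} if it joins the inner and outer boundary circuits. Let $k$ be the number of crossing interfaces, which is even. We call $A(z,r)$ \emph{regular} in the following two cases.
\begin{itemize}
\item We have $k=0$, and $A(z,r)$ contains a clean circuit around $z$ with no switch.
\item We have $k>0$, and there are disjoint crossing sets $\mathcal C_1,\dots,\mathcal C_k$, alternately low and high. There are also sets $E_i$ of at least $r^{7/4-\delta}$ steep edges joining $\mathcal C_i$ to $\mathcal C_{i+1}$, with indices modulo $k$. Every choice of one edge from each $E_i$ is the set of switches of a circuit around $z$ with sites in $\bigcup_i\mathcal C_i$.
\end{itemize}
The next lemma is a stability statement in the spirit of \cite{Kes,GPS}.

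\begin{lem}\label{regular}
As $r\to\infty$, the probability that $A(z,r)$ is regular tends to one, uniformly in $h\le r^{-3/4-\delta}$.
\end{lem}

\begin{proof}
Write $A=A(z,r)$, and take all clusters inside $A$. We write $\lesssim$ for an inequality up to a factor $r^{o(1)}$.

\emph{Step 1: crossing clusters are stable.} Let $d_x$ be the distance from $x\in A$ to the boundary of $A$. Call $x$ \emph{decisive} if $t:=\zeta_x\in[-h,0]$ and, in the $t$-coloring, $x$ has four alternating arms to distance $\min\{d_x,r/10\}$ and a blue arm inside $A$ to distance $r/10$.

Let $d_x'$ be the distance from $x$ to the six inner corners. For the following count, truncate $d_x$ and $d_x'$ to $[1,r]$. Within distance $cd_x'$ of $x$, the set $A$ lies in a lattice half-plane whose boundary passes within $Cd_x$ of $x$. By (P1), $x$ is decisive with probability $\lesssim h\,d_x^{-5/4}(d_x/d_x')^{1/3}$. At most $Cdd'$ sites have $d_x\asymp d$ and $d_x'\asymp d'$. Summing over dyadic $d\le d'\le r$ shows that the expected number of decisive sites is $\lesssim hr^{3/4}\le r^{-\delta}$. We may therefore work on the event that there is none.

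Decrease $t$ from $0$ to $-h$, so that sites turn red one at a time. A site that destroys the last blue circuit around $z$ is decisive. So is a site $x$ whose removal from a blue crossing cluster leaves either no crossing cluster or several. Indeed, unless $x$ is on the boundary, two different remaining pieces then join neighbors of $x$ to the boundary. Hence a blue circuit around $z$ at $t=0$ yields a low circuit around $z$. Also, each blue crossing cluster at $t=0$ contains exactly one low crossing cluster.

\emph{Step 2: few edges are lost.} Call an edge \emph{central} if it is at distance at least $2r$ from the boundary of $A$. Call a central edge of a crossing interface \emph{lost} if its blue endpoint $y$ is not in a low crossing cluster. In that case $y$ leaves its crossing cluster when some site $x$ turns red, at a level $t=\zeta_x\in[-h,0]$.

Let $d=\|x-y\|$. If $x\ne y$, the removal of $x$ leaves a crossing piece and a different piece containing $y$. So $d<r/10$, since $x$ is not decisive. In the $t$-coloring there are four alternating arms from $x$ to distance $d/3$. There are two arms of different colors around $y$ up to distance $d/3$, and again from distance $2d$ to distance $r$. These events involve disjoint sets of sites. Including the case $x=y$, the expected number of lost edges is
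\[
\lesssim r^2\sum_{\|x-y\|\le r}h\,(1+\|x-y\|)^{-5/4}\,r^{-1/4}\lesssim hr^{5/2}\le r^{7/4-\delta}\;.
\]
With high probability, at most $r^{7/4-\delta/2}$ edges are lost. Steps 1 and 2 also hold with the colors exchanged.

\emph{Step 3: conclusion.} If $k=0$, the $0$-coloring has a monochromatic circuit around $z$, and Step 1 applies. If $k>0$, the crossing interfaces separate $k$ crossing clusters of alternating colors. Let $\mathcal C_i$ be the low or high crossing cluster contained in the $i$-th of them.

By (P3), each crossing interface has at least $r^{7/4-\delta/4}$ central edges with high probability. Given the $0$-coloring, the variables $|\zeta_y|$ are independent and uniform. So, with high probability, a fixed fraction of these edges is steep on every crossing interface. By Step 2, at least $r^{7/4-\delta}$ of them join $\mathcal C_i$ to $\mathcal C_{i+1}$, and we let these form $E_i$. Choose one edge from each $E_i$, and connect the chosen edges by simple paths in the sets $\mathcal C_i$. The resulting circuit crosses the first interface exactly once, so it surrounds $z$.
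\end{proof}

For $j\in\{2,4,6\}$, call an annulus \emph{$j$-open} if it is not regular or has at least $j$ crossing interfaces. By (P1) and Lemma \ref{regular}, we can fix $\lambda$ so large that $A(z,r)$ is $j$-open with probability at most $\lambda^{-\mathfrak a_j+\delta}$, whenever $r$ is large and $h\le r^{-3/4-\delta}$.

Let $\cO_j(z;r,r')$ be the event that all annuli $A(z,\lambda^i)$ contained in $\Lambda(z,r')\setminus\Lambda(z,r)$ are $j$-open. These annuli are disjoint, so
\begin{equation}\label{arm}
\PP[\cO_j(z;r,r')]\le C\,(r/r')^{\mathfrak a_j-\delta}\qquad\text{if }r\ge1\text{ and }h\le(r')^{-3/4-\delta}\;.
\end{equation}

A marginal site $x$ is an \emph{$r$-pass} if $\cO_4(x;2,r)$ holds. A marginal site that is not an $r$-pass is surrounded, within $\Lambda(x,r)$, by a clean circuit with at most two switches. The low sites of such a circuit form a connected set, and so do its high sites.

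\subsection{Quiet circuits and good points}
Until Section \ref{sec8}, we fix
\[
h=\eps^{1-\delta}\;,\qquad N=\lceil\eps^{-7/3+\eta/2}\rceil\;,\qquad b_0=\eps^{11\delta}\;,\qquad b_1=\eps^{3\gamma}\;.
\]
By \eqref{scales}, we have $h\le(R')^{-3/4-\delta}$ and $R^{7/4-\delta}\ge2N+1$.

An edge $\mathsf e_0$ is \emph{quiet} if there are distinct steep edges $\mathsf e_{-N},\dots,\mathsf e_N$ and clean circuits $\Gamma_1,\dots,\Gamma_N$, all within distance $2R'$ of $\mathsf e_0$, with the following properties:
\begin{itemize}
\item the switches of $\Gamma_j$ are $\mathsf e_{-j}$ and $\mathsf e_j$;
\item the interiors $\Omega_j$ of the circuits $\Gamma_j$ increase with $j$;
\item $\Omega_j$ contains the open edges $\mathsf e_i$ with $|i|<j$.
\end{itemize}
A clean circuit is \emph{quiet} if all its switches are quiet.

Consider a regular annulus $A(z,r)$ with $R\le r\le R'/\lambda$. Take $2N+1$ edges of $E_i$, and spanning trees of $\mathcal C_i$ and $\mathcal C_{i+1}$. After the trees are contracted, these edges become parallel edges of a plane graph, so they are linearly ordered. The middle one is quiet, with $\Gamma_j$ the unique circuit formed by $\mathsf e_{\pm j}$ and the trees. Consequently:
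\begin{equation}\label{quiet}
\parbox{0.85\textwidth}{if $\cO_j(z;R,R')$ fails, then $\Lambda(z,R)$ is surrounded within $\Lambda(z,R')$ by a quiet circuit with fewer than $j$ switches.}
\end{equation}

A site $z$ is \emph{good} if the following conditions hold.
\begin{itemize}
\item[(G1)] For $j=1,3,6$, the set $\Lambda(z,(j+1)n)\setminus\Lambda(z,jn)$ contains a circuit around $z$ with all labels at least $-\eps$, and one with all labels at most $\eps$.
\item[(G2)] Every site of $\Lambda(z,4n)$ is surrounded, within distance $2R'$, by a quiet circuit with at most four switches.
\item[(G3)] There are at most $1/b_0$ $R'$-passes in $\Lambda(z,4n)$, and all their neighbors $y$ satisfy $|\zeta_y|\ge b_0$.
\end{itemize}
Goodness is determined by the labels in $\Lambda(z,8n)$, and it is invariant under $\zeta\mapsto-\zeta$.

\begin{lem}\label{good}
The probability that $z$ is good tends to one as $\eps\to0$. If $z$ is good, there exist:
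\begin{enumerate}
\item a circuit in $\Lambda(z,9n/2)$ surrounding $\Lambda(z,11n/4)$, whose labels are at least $-\eps$ and whose marginal sites are $R'$-passes in $\Lambda(z,4n)$;
\item a quiet circuit in $\Lambda(z,5n/2)$ surrounding $\Lambda(z,n/2)$, with at most $4/b_0$ switches.
\end{enumerate}
\end{lem}

\begin{proof}
By (P2), condition (G1) fails with negligible probability. Cover $\Lambda(z,4n)$ by $C(n/R)^2$ hexagons of radius $R$. By \eqref{arm} and \eqref{quiet}, condition (G2) fails with probability at most $C(n/R)^2(R/R')^{35/12-\delta}=o_\eps(1)$. The expected number of $R'$-passes in $\Lambda(z,4n)$ is at most $Cn^2h(R')^{-5/4+\delta}\le C\eps^{-10\delta}$. Requiring a neighbor with $|\zeta_y|<b_0$ gives an extra factor $6b_0$. So (G3) fails with probability $O(\eps^\delta)$.

For (1), start from the circuit of (G1) with $j=3$ and labels at least $-\eps$. It has no low site. Suppose that it visits a marginal site $x$ that is not an $R'$-pass. It enters and leaves the clean circuit around $x$ at high sites. We replace this excursion by a path of high sites in $\Lambda(x,R')$. This preserves the winding number around $z$ and reduces the number of visits to marginal sites. After finitely many steps, we have a closed walk whose marginal sites are all $R'$-passes. It lies within distance $R'$ of the initial circuit, and it contains a circuit around $z$.

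For (2), do the same with $j=1$. Then bypass each remaining marginal site along its circuit from (G2), and again extract a circuit around $z$.
\end{proof}

\subsection{The event $\mathcal S$}
We next show that, with a probability much closer to one than $1-(R/n)^2$, the box $\Lambda(R)$ communicates with at most two wells through at most one saddle.

\begin{lem}\label{simple}
There is an event $\mathcal S$, determined by the labels in $\Lambda(8n)$, with $\PP[\mathcal S^c]\le C\eps^{11\gamma/4-11\delta}$ and the following properties. On $\mathcal S$, condition \textup{(G1)} holds at $0$, and $\Lambda(R)$ is surrounded by a quiet circuit $\Gamma\subset\Lambda(R')$ with at most four switches. If $\Gamma$ has four switches, then one of the following holds, with all paths in $\Lambda(2R')$.
\begin{enumerate}
\item The two low parts of $\Gamma$ are joined by a path of low sites.
\item The two high parts of $\Gamma$ are joined by a path of high sites.
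\item There is a marginal site $x$ inside $\Gamma$ whose neighbors all satisfy $|\zeta_y|\ge b_1$. The low parts are joined by a path through $x$ whose other sites are low. The high parts are joined by a path through $x$ whose other sites are high.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho$ range over the powers of $\lambda$ in $[R,R'/\lambda]$. Let $\mathcal S$ be the event that (G1) holds at $0$, that $\cO_6(0;R,R')$ fails, and that neither of the following occurs for any $\rho$.
\begin{itemize}
\item[$(\mathrm a_\rho)$] Some $(\lambda\rho/3)$-pass in $\Lambda(\lambda\rho)$ has a neighbor $y$ with $|\zeta_y|<b_1$.
\item[$(\mathrm b_\rho)$] The events $\cO_6(0;R,\rho)$ and $\cO_4(0;\rho,R')$ hold, and $\Lambda(\lambda\rho)$ contains two distinct $(\lambda\rho/3)$-passes $x,x'$.
\end{itemize}

\emph{Probability of $\mathcal S^c$.} By \eqref{arm}, $\sum_\rho\PP[\mathrm a_\rho]\le Cb_1\sum_\rho h\rho^{3/4+\delta}\le Cb_1$.

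For $(\mathrm b_\rho)$, fix $x$ and $x'$. Put $d=\|x-x'\|$, $r_x=\max\{\|x\|,R\}$ and $\mathfrak a=5/4-\delta$. Both sites are marginal, and the events
\[
\cO_4(x;2,\min\{d,r_x\}/3)\;,\qquad\cO_4(x';2,\min\{d,r_{x'}\}/3)\;,\qquad\cO_4(x;2d,r_x/3)
\]
hold. These five conditions involve disjoint sets of sites in $\Lambda(x,r_x/3)\cup\Lambda(x',r_{x'}/3)$. Their joint probability is at most $Ch^2d^{-\mathfrak a}r_x^{-\mathfrak a}$ if $d\le r_x/6$, and at most $Ch^2r_x^{-\mathfrak a}r_{x'}^{-\mathfrak a}$ otherwise. The sum of these bounds over $x,x'$ is at most $Ch^2\rho^{4-2\mathfrak a}\le C(\rho/R')^{3/2+2\delta}$.

The two hexagons meet at most four of the annuli $A(0,\lambda^i)$ with $\lambda^i\ge R$. The other annuli are independent of them. Hence
\[
\PP[\mathrm b_\rho]\le C\Big(\frac R\rho\Big)^{\frac{35}{12}-\delta}\Big(\frac\rho{R'}\Big)^{\frac54-\delta}\Big(\frac\rho{R'}\Big)^{\frac32+2\delta}\le C\Big(\frac R{R'}\Big)^{\frac{11}4}\Big(\frac R\rho\Big)^{\frac16-\delta}.
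\]
Sum over $\rho$, and use (P2) and \eqref{arm} for the first two conditions in the definition of $\mathcal S$. Since $R/R'\asymp\eps^{\gamma-4\delta}$, this gives the stated bound.

\emph{Construction of $\Gamma$.} Assume $\mathcal S$. If $\cO_4(0;R,R')$ fails, then \eqref{quiet} provides $\Gamma$. Otherwise, take the smallest $\rho$ for which $A(0,\rho)$ is not $6$-open. This annulus is regular with four crossing interfaces, so it contains a quiet circuit $\Gamma$ with four switches. Let $\mathcal C_1$ and $\mathcal C_3$ be its low crossing sets. Since $(\mathrm b_\rho)$ fails, there is at most one $(\lambda\rho/3)$-pass inside $\Gamma$.

Suppose that (1) and (2) fail. Since (2) fails, planar duality in the closed interior of $\Gamma$ gives a path from $\mathcal C_1$ to $\mathcal C_3$ with no high site. Let $x'$ be a marginal site on it that is not a pass. Let $\Gamma'\subset\Lambda(x',\lambda\rho/3)$ be a clean circuit around $x'$ with at most two switches.

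The set $\mathcal C_1$ is too large to fit inside $\Gamma'$. So $\Gamma'$ meets, at a low site, either $\mathcal C_1$ or the part of the path before $x'$. The same is true on the side of $\mathcal C_3$. We can therefore avoid $x'$ by using the low sites of $\Gamma'$. Repeating this, we obtain a path whose marginal sites are all passes inside $\Gamma$. Since (1) fails, it goes through the unique pass $x$. The same argument applies to the high parts. As $(\mathrm a_\rho)$ fails, we obtain (3).
\end{proof}

\section{Analysis of Solutions}\label{sec6}

This section is deterministic. We fix a site $z$ satisfying (G1), a medium, and a solution $(u,v)$ on $\Lambda(z,8n)$ with
\[
\En(\Lambda(z,8n))\le1\;.
\]
The three lemmas below use only the first bound in \eqref{F}, so they apply equally to the dual solution.

\subsection{Flatness on quiet circuits}

\begin{lem}\label{flat}
We have $|\nabla u|+|\nabla v|\le\eps^{-C}$ on $\Lambda(z,5n)$. Moreover, $G$ is negligible on $\Lambda(z,5n)\cap\{|U|\ge\eps^{1-\delta/2}\}$ and on every quiet edge in $\Lambda(z,9n/2)$.
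\end{lem}

\begin{proof}
By \eqref{int}, $G\le C\eps^{-5}$ on $\Lambda(z,7n)$. Consider the two circuits of (G1) with $j=6$. On one of them $s\ge c$, and on the other $s\le C$. So the oscillation of $u$ on the former, and that of $v$ on the latter, are at most $\eps^{-C}$. The maximum principle and \eqref{int} give the first claim.

Since $G=\sqrt s|\nabla u|=|\nabla v|/(\bk\sqrt s)$, the claim on $\{|U|\ge\eps^{1-\delta/2}\}$ follows. In particular, $\nabla u$ is negligible where $U\le-\eps^{1-\delta/2}$, which includes all edges between low sites. Likewise, $\nabla v$ is negligible where $U\ge\eps^{1-\delta/2}$, which includes all edges between high sites.

Now let $\mathsf e_0$ be quiet. We prove a decay estimate of Saint-Venant type for $\En_j=\En(\Omega_j)$. Let $1<j<N$, and let $\mathsf e$ be one of $\mathsf e_{\pm j}$. As $\mathsf e$ is steep, $|U|\ge c$ within a fixed distance $c_1$ of its endpoints.

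Fix $c_0\ll c_1$. For $0\le w\le c_0$, remove from $\mathsf e$ the two end segments of length $c_1/2$. Translate the rest by $w$ in the normal direction, away from $\Omega_j$, and reconnect it to the endpoints by segments. Let $\xi$ be the arc length on the translated part, increasing toward the high endpoint. By \eqref{phi}, $\partial_\xi U\ge c$ there. With $\xi_0$ the initial point, Young's inequality gives
\begin{equation}\label{hardy}
\int|u(\xi)-u(\xi_0)|\,|\nabla v(\xi)|\,d\xi\le\bk\iint_{\xi'<\xi}e^{-c(\xi-\xi')/2\eps}\,G(\xi)G(\xi')\,d\xi'd\xi\le C\bk\eps\int G^2\,d\xi\;.
\end{equation}

Modify both switches of $\Gamma_j$ in this way. The new curve encloses $\Omega_j$, so $\En_j\le\oint(u-u(y))\,dv$ along it, where $y$ is a low site of $\Gamma_j$. Outside the two translated parts, either $u-u(y)$ or $\nabla v$ is negligible. The triangles adjacent to $\mathsf e_{\pm j}$ lie in $\Omega_{j+1}\setminus\Omega_{j-1}$. Averaging \eqref{hardy} over $w$, we get
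\[
\En_{j-1}\le\En_j\le C\bk\eps\,(\En_{j+1}-\En_{j-1})+\negl\;.
\]
Iteration yields $\En_1\le\exp\{-cN/(1+\bk\eps)\}+\negl$. This is negligible because $N/(1+\bk\eps)\ge c\eps^{-\eta/2}$. Since $\Omega_1$ contains both triangles adjacent to $\mathsf e_0$, the bound \eqref{int} applies at the points of $\mathsf e_0$ where $|U|\le\eps^{1-\delta/2}$. This completes the proof.
\end{proof}

Let $\Gamma\subset\Lambda(z,9n/2)$ be a quiet circuit. It consists of \emph{low arcs}, where $U\le0$, and \emph{high arcs}, where $U\ge0$. By Lemma \ref{flat}, $\nabla u$ is negligible on the low arcs and $\nabla v$ is negligible on the high arcs.

Let $(u',v')$ be a second solution with these properties, for a medium with the same potential on $\Gamma$. Choose a site $y_I$ on each low arc $I$. Then
\begin{equation}\label{poly}
\oint_\Gamma u\,dv'=\sum_Iu(y_I)\int_Idv'+\negl\,|\Gamma|^2\;,
\end{equation}
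where $|\Gamma|$ is the length of $\Gamma$.

If $\Gamma$ has four switches, choose sites $x_1,\dots,x_4$ on its successive arcs, with $x_1$ low. Put
\[
\alpha=u(x_1)-u(x_3)\;,\qquad\beta=v(x_2)-v(x_4)\;.
\]
These are the potential difference and the current between the two wells. If $\Gamma$ has fewer switches, put $\alpha=\beta=0$. Define $\alpha',\beta'$ in the same way from $(u',v')$. All four numbers are bounded by $\eps^{-C}$. With $\Omega$ the interior of $\Gamma$, formula \eqref{poly} becomes
\begin{equation}\label{ab}
\oint_\Gamma u\,dv'=\alpha\beta'+\negl\;,\qquad\En(\Omega)=\alpha\beta+\negl\;.
\end{equation}

\subsection{Current through a saddle}
The next lemma is a form of the upper bound of transition state theory.

\begin{lem}\label{tst}
Let $\Gamma\subset\Lambda(z,9n/2)$ be a quiet circuit with at most four switches. Let $b\in\{b_0,b_1\}$, and fix $k>0$. Let $x$ be a marginal site inside $\Gamma$ with $s(x)\le\eps^{-k}$, and let $y_1,y_2$ be neighbors of $x$ with labels at least $b$. Then $y_1$ and $y_2$ are joined in $\Lambda(x,1)$ by a curve on which the oscillation $M$ of $v$ satisfies
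\begin{align}
M&\le|\beta|+\negl\;,\label{M1}\\
M&\le(1+Cb)\,\bk\,s(x)\,|\alpha|+Cb^{-2}\sqrt{s(x)}+\negl\;.\label{M2}
\end{align}
\end{lem}

\begin{proof}
\emph{Truncation.} Let $\tilde u$ be $u$ truncated to the smallest interval containing its values on the low arcs. If there is no low arc, let $\tilde u$ be a constant value taken by $u$ on $\Gamma$. Define $\tilde v$ in the same way from the high arcs. Then $\osc\tilde u\le|\alpha|+\negl$ and $\osc\tilde v\le|\beta|+\negl$.

The function $u-\tilde u$ vanishes on the low arcs, and its gradient is almost everywhere $0$ or $\nabla u$. By \eqref{wedge}, and then by duality,
\begin{equation}\label{trunc}
\int_\Omega s\,|\nabla(u-\tilde u)|^2=\oint_\Gamma(u-\tilde u)\,dv=\negl\;,\qquad\int_\Omega s^{-1}|\nabla(v-\tilde v)|^2=\negl\;.
\end{equation}

\emph{Choice of the curve.} Let $\mathfrak p$ be the broken line from the midpoint of $[y_1,x]$ through $x$ to the midpoint of $[x,y_2]$. Parametrize each half by the distance $\xi$ from $x$. Let $w=b^2\eps^{1/p}$, and consider the translates $\mathfrak p+q$ with $|q|\le w$. They lie in $\Omega$.

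Since $h\ll b$, \eqref{phi} gives $\partial_\xi U\ge cb\,\xi^{p-1}$ on $\mathfrak p$. For $\xi\ge C_1w/b$, translation changes this derivative by at most $Cw\xi^{p-2}$. So the same lower bound, with a smaller $c$, holds on that part of $\mathfrak p+q$, provided $C_1$ is large. On the part $\xi\le C_1w/b$, both $|U-U(x)|$ and the total variation of $U$ are at most $Cb\eps$.

It follows that $s\le Cs(x)e^{-cb\xi^p/\eps}$ on $\mathfrak p+q$. It also follows that every subarc $I$ of $\mathfrak p+q$, with endpoints $y$ and $y'$, satisfies
\begin{equation}\label{TV}
s(y)+s(y')+\int_I|ds|\le(2+Cb)\,s(x)\;.
\end{equation}
The first bound gives $\int_{\mathfrak p+q}s\le Cs(x)\,w\,b^{-3}$. For $\psi\ge0$, the average over $q$ of $\int_{\mathfrak p+q}\psi^2$ is at most $Cw^{-1}\|\psi\|_{L^2(\Omega)}^2$. By the inequalities of Markov and Cauchy--Schwarz, we can fix $q$ such that
\begin{equation}\label{trace}
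\int_{\mathfrak p+q}\sqrt s\,\psi\le Cb^{-2}\sqrt{s(x)}\,\|\psi\|_{L^2(\Omega)}
\end{equation}
for each of $\psi=G$, $\psi=\sqrt s\,|\nabla(u-\tilde u)|$ and $\psi=|\nabla(v-\tilde v)|/\sqrt s$.

Join the ends of $\mathfrak p+q$ to the two midpoints, and continue along the edges to $y_1$ and $y_2$. On the added segments $U\ge cb$, so $\nabla v$ is negligible there.

\emph{The two bounds.} By \eqref{trunc} and \eqref{trace}, the variation of $v-\tilde v$ along $\mathfrak p+q$ is negligible. This proves \eqref{M1}. Next, \eqref{conj} gives, for any subarc $I$,
\[
\Big|\int_Idv\Big|\le\bk\,\Big|\int_Is\,d\tilde u\Big|+\bk\int_Is\,|\nabla(u-\tilde u)|+\int_I\sqrt s\,G\;.
\]
In the first integral, subtract from $\tilde u$ the midpoint of its range and integrate by parts. By \eqref{TV}, this integral is at most $(1+Cb)\,s(x)\osc\tilde u$ in absolute value. The other two terms are bounded by \eqref{trunc} and \eqref{trace}. This proves \eqref{M2}.
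\end{proof}

We deduce that, at a good point, the equation behaves on scale $n$ as if its ellipticity ratio were only $\eps^{-C\delta}$.

\begin{lem}\label{oscl}
If $z$ is good, then on $\Lambda(z,5n/2)$ we have
\[
\osc v\le Cb_0^{-3}\,\bk^{1/2}\;,\qquad\osc u\le Cb_0^{-3}\,\bk^{-1/2}\;.
\]
\end{lem}

\begin{proof}
Take the circuit of Lemma \ref{good}(1), and let $x$ be one of its marginal sites. Then $s(x)\le C$. By (G3), the two neighbors of $x$ on the circuit have labels at least $b_0$. Apply Lemma \ref{tst} with the circuit given by (G2). By \eqref{ab} and \eqref{M1}, we have $M|\alpha|\le2$. Multiplying \eqref{M2} by $M$ gives $M^2\le C\bk+Cb_0^{-2}M$. Hence $M\le Cb_0^{-2}\bk^{1/2}$.

Replace the two edges at each such $x$ by the curve of Lemma \ref{tst}. There are at most $1/b_0$ replacements, and $\nabla v$ is negligible on all other edges. The resulting closed curve winds around $\Lambda(z,5n/2)$, so the maximum principle gives the bound for $v$. The bound for $u$ follows by duality.
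\end{proof}

\subsection{Proof of Proposition \ref{local}}

\begin{proof}[Proof of Proposition \ref{local}]
Take $\mathcal S$ and $\Gamma$ from Lemma \ref{simple}. Divide all solutions by $\sqrt{X_0}$, so that the results of this section apply with $z=0$.

\emph{Bound on $X_1$.} The number $\alpha$ is linear in $u$. After rotating the pair $(u_1,u_2)$, we may therefore assume that $\alpha=0$ for $u_1$. By \eqref{ab}, the energy of $u_1$ inside $\Gamma$ is negligible. By the Cauchy--Schwarz inequality, $X_1$ is negligible.

\emph{Bound on $X_2$.} Let $\kappa\ge\eps^{-\eta}$. Let $(u,v)$ and $(u',v')$ be the solutions in one term of \eqref{X2}. By \eqref{ab}, it suffices to show that
\begin{equation}\label{goal}
|\alpha'\beta-\alpha\beta'|\le C\eps^{3\gamma}\;.
\end{equation}
We may assume that $\Gamma$ has four switches. In case (1) of Lemma \ref{simple}, $\alpha$ and $\alpha'$ are negligible. In case (2), $\beta$ and $\beta'$ are negligible.

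Consider case (3). Put $g=\bk s(x)$, and let $g'$ be its value in the second medium. By \eqref{F},
\[
g/g'=\exp\{O(h^2/\eps)\}=1+O(\eps^{1/2})\;.
\]
Suppose that $s(x)\le\eps^k$. Then $|\nabla v|\le\eps^{k-C}$ along the path joining the high parts of $\Gamma$, and the same holds for $v'$. So $|\beta|,|\beta'|\le\eps^{k-C}$, which proves \eqref{goal} if $k$ is a large constant. The case $s(x)\ge\eps^{-k}$ is dual.

In the remaining case, put $A=\alpha\sqrt g$ and $B=\beta/\sqrt g$. Apply Lemma \ref{tst} with $b=b_1$ to the neighbors of $x$ on the path joining the high parts. Along the rest of that path $\nabla v$ is negligible, so $|\beta|\le M+\negl$. Note that $b_1^{-2}\bk^{-1/2}\le b_1$. Hence \eqref{M2} and its dual give
\[
|B|\le(1+Cb_1)|A|+Cb_1\;,\qquad|A|\le(1+Cb_1)|B|+Cb_1\;.
\]
By \eqref{ab}, $AB$ lies within a negligible distance of $[0,1]$. Therefore
\begin{equation}\label{ohm}
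|A|+|B|\le C\;,\qquad|A-B|\le Cb_1\;.
\end{equation}
The same bounds hold for $A'=\alpha'\sqrt{g'}$ and $B'=\beta'/\sqrt{g'}$. Since
\[
\alpha'\beta-\alpha\beta'=A'B\sqrt{g/g'}-AB'\sqrt{g'/g}\;,
\]
we obtain \eqref{goal}.
\end{proof}

Estimate \eqref{ohm} is Ohm's law $\beta\approx\bk\,e^{-U(x)/\eps}\alpha$ for the two wells. It plays the role that the Eyring--Kramers constant of a saddle plays in \cite{LS2}.

\section{Proof of Proposition \ref{decouple}}\label{sec7}

We need the positivity of the Jacobian of harmonic coordinates, which is known from \cite{AN}. We recall the short argument in our setting.

\begin{lem}\label{jac}
On the torus, $\nabla u_1\wedge\nabla u_2>0$ everywhere.
\end{lem}

\begin{proof}
Let $u$ be a nontrivial linear combination of $u_1$ and $u_2$. The function $f=\partial_1u-i\partial_2u$ is doubly periodic, is not identically zero, and satisfies $|\bar\partial f|\le\eps^{-5}|f|$. By the similarity principle, $f$ is locally the product of a holomorphic function and a continuous nonvanishing function. So its zeros are isolated and have positive index. The indices on a torus sum to zero, hence there is no zero. Thus $\nabla u_1\wedge\nabla u_2$ never vanishes, and its mean is one.
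\end{proof}

The rest of the proof compares solutions before and after a local change of the medium. Such comparisons are standard in uniformly elliptic homogenization; see \cite{GO}. Here Lemma \ref{oscl} replaces uniform ellipticity.

\begin{proof}[Proof of Proposition \ref{decouple}]
\emph{Step 1: a large quiet circuit.} Let $m_i=10^i\lceil\eps^{-\delta}\rceil$, for those $i\ge0$ with $100\,m_in\le L$. Let $\mathcal G_i$ be the event that the lattice $(n/2)\T$ has a circuit of good points around $0$ in $\Lambda(4m_in)\setminus\Lambda(3m_in)$. This event depends only on the labels in $\Lambda(5m_in)\setminus\Lambda(2m_in)$. On the coarse lattice, goodness has a bounded range of dependence and a probability tending to one. A Peierls argument gives $\PP[\mathcal G_i^c]\le e^{-m_i}$.

Suppose that $\mathcal G_i$ holds, and write $m=m_i$. For each point $z$ of the coarse circuit, take the circuit of Lemma \ref{good}(2). The interiors of these circuits form a connected set containing the coarse circuit. The outer boundary of this set is a quiet circuit $\Gamma$. It surrounds $\Lambda(2mn)$, has at most $Cm^2/b_0$ switches, and has length at most $Cm^2n^2$.

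Call a medium a \emph{modification} if it differs from the given one only in the labels and types in $\Lambda(mn)$. Let $(u,v)$ and $(u',v')$ be solutions for two modifications, with any signs of $\kappa$. Let $\En$ and $\En'$ be their energies in $\Lambda(5mn)$. Lemmas \ref{flat} and \ref{oscl} apply at every point of the coarse circuit. Thus \eqref{poly} holds for the normalized solutions, and
\[
\osc_\Gamma u\cdot\osc_\Gamma v'\le Cm^4b_0^{-6}\sqrt{\En\En'}\;.
\]
Since $b_0^{-1}\le m^{11}$, we conclude that
\begin{equation}\label{big}
\Big|\oint_\Gamma u\,dv'\Big|\le Cm^6b_0^{-7}\sqrt{\En\En'}\le m^{90}\sqrt{\En\En'}\;.
\end{equation}

\emph{Step 2: comparison of energies.} Now let $u$ and $u'$ be solutions on the torus for two modifications $a$ and $a'$, with the same slope and the same sign of $\kappa$. Then $u'-u$ is periodic, so
\[
\int_{\mathsf T}\nabla(u'-u)\cdot(a'\nabla u'-a\nabla u)=0\;.
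\]
The part of this integral over the interior $\Omega$ of $\Gamma$ equals $\oint_\Gamma(u'-u)\,d(v'-v)$. Outside $\Omega$ we have $a=a'$. Hence
\[
\En(\Omega)+\En'(\Omega)+\int_{\mathsf T\setminus\Omega}s\,|\nabla(u'-u)|^2=\oint_\Gamma(u\,dv'+u'\,dv)\;.
\]
With \eqref{big}, this gives $\En'\le2\En+4m^{90}\sqrt{\En\En'}$. Therefore $\En'\le Cm^{180}\En$.

Let $W_i$ be the supremum of $\En^{\rm tot}(\Lambda(5m_in))$ over all modifications. We have shown that, on $\mathcal G_i$, it is at most $Cm_i^{180}$ times the actual value. By stationarity,
\begin{equation}\label{W}
\EE[\mathbf 1_{\mathcal G_i}W_i]\le Cm_i^{182}\,n^2\,\Sigma(t)\;.
\end{equation}

\emph{Step 3: independence.} Let $X=X_0+|X_1|+|X_2|$. Clearly $X_0\le W_i$. On $\mathcal G_i$, Lemma \ref{jac} and \eqref{wedge} give
\[
0\le X_1\le\kappa\int_\Omega s\,\nabla u_1\wedge\nabla u_2=\frac12\oint_\Gamma(u_1\,dv_2-u_2\,dv_1)\;.
\]
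Together with \eqref{X2} and \eqref{big}, this shows that $X\le Cm_i^{90}W_i$ on $\mathcal G_i$.

The variable $\mathbf 1_{\mathcal G_i}W_i$ does not depend on the labels in $\Lambda(m_in)$. So it is independent of $\mathcal A$, and also of $\mathcal G_{i-1}$. We decompose according to the first $i$ for which $\mathcal G_i$ holds. The probability that there is no such $i$ is exponentially small in $L$, while $X=O(L^2)$ deterministically at fixed $\eps$. By \eqref{W},
\[
\EE[\mathbf 1_{\mathcal A}X]\le C\Big(m_0^{272}\,\PP[\mathcal A]+\sum_{i\ge1}m_i^{272}e^{-m_{i-1}}\Big)\,n^2\,\Sigma(t)+o_L(1)\;.
\]
The sum is negligible and $Cm_0^{272}\le\eps^{-300\delta}$. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{opt}}\label{sec8}

We use a test function with a boundary layer along the level line $\{U=0\}$, following the variational approach of \cite{FP}. The width of the layer is the one predicted in \cite{Is}.

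In this section $\delta>0$ is a new small constant, and we apply Section \ref{sec52} with
\[
P=\kappa/\eps\ge\eps^{-13/3-\eta}\;,\qquad h=P^{-3/13}\le\eps\;,\qquad r=\lfloor h^{-1/(3/4+\delta)}\rfloor\;.
\]
Choose $c_2>0$ so that $|U|\ge c_2h$ on every edge with two low or two high endpoints. Let $\mathcal B=\{|U|<c_2h\}$. On $\mathcal B$ we have $s\asymp1$. The function $Y=\kappa(s-1)$ satisfies $|Y|\asymp P|U|$ and $|\nabla Y|\le CP$ there. Fix a unit vector $e$.

\subsection{A slowly varying coordinate on $\mathcal B$}
A curve in $\mathcal B$ can meet a clean circuit only at a switch. If it crosses a regular annulus $A(z,r)$, it must therefore meet every edge of some $E_i$. Its length in that annulus is then at least $cr^{7/4-\delta}$.

We combine this with Lemma \ref{regular} and a Peierls argument on $r\T$. Fix a point $x$ and a number $m\ge1$. Outside an event of probability $Ce^{-cm}$, every curve from $x$ to a point $x'$ with $|x-x'|\ge mr$ crosses at least $c|x-x'|/r$ disjoint regular annuli. If the curve lies in $\mathcal B$, its length is thus at least $|x-x'|/\mu$, where $\mu=Cr^{-3/4+\delta}$. For $x\in\mathcal B$, define
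\[
\Theta(x)=\inf\big\{e\cdot x'+\mu\,|\mathfrak p|:\ \mathfrak p\text{ is a curve in }\mathcal B\text{ from some }x'\text{ to }x\big\}\;.
\]
Then $|\nabla\Theta|\le\mu$. The field $(e\cdot x-\Theta(x))/r$ is stationary and nonnegative, with an exponential tail.

On each component of $\{|U|>c_2h/4\}$, let $\bar\Theta$ be the infimum of $e\cdot x$ over that component. By (P2), the diameters of these components have exponential tails on the scale $h^{-4/3-\delta}$. So $h^{4/3+\delta}(\Theta-\bar\Theta)$ has bounded moments of every order on the set where both functions are defined.

\subsection{The test function}
Choose a smooth function $K$ with $K(Y)=Y$ where $|U|\le c_2h/3$ and $K(Y)=0$ where $|U|\ge c_2h/2$. We can arrange that $|K^{(j)}|\le C(Ph)^{1-j}$ for $j=0,1,2$. Set
\[
f=K'(Y)\,(\Theta-\bar\Theta)+\bar\Theta\;,\qquad g=[YK'(Y)-K(Y)]\,(\Theta-\bar\Theta)\;.
\]
This means $(f,g)=(\Theta,0)$ where $|U|\le c_2h/3$, and $(f,g)=(\bar\Theta,0)$ where $|U|\ge c_2h/2$. Both functions are locally Lipschitz, and their gradients vanish outside $\mathcal B$. On $\mathcal B$,
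\begin{equation}\label{fg}
Y\nabla f-\nabla g=K(Y)\nabla\Theta\;,\qquad|\nabla f|\le C\mu+Ch^{-1}|\Theta-\bar\Theta|\,\mathbf 1\{|U|\ge c_2h/3\}\;.
\end{equation}

On a clean circuit with no switch, $f$ is constant and $g=0$. By (P2), each point is surrounded by finitely many such circuits. Inside each maximal one, we redefine $f$ and $g$ to be these constants. This is consistent, because two maximal circuits whose closed interiors meet must themselves meet.

Let $\mathcal F$ be the union of these closed interiors. The gradients now vanish outside $\mathcal B\setminus\mathcal F$, and $f-e\cdot x$ and $g$ are stationary and square integrable. If $x\notin\mathcal F$, then $\cO_2(z;2,r)$ holds for a vertex $z$ of the triangle containing $x$. This event is independent of $U(x)$, and $U(x)$ has a bounded density. By \eqref{arm},
\begin{equation}\label{vol}
\PP[x\in\mathcal B\setminus\mathcal F]\le Ch\,r^{-1/4+\delta}\;.
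\end{equation}

\begin{proof}[Proof of Theorem \ref{opt}]
Let $u$ be the stationary solution of slope $e$. Since $\langle\nabla f\rangle=e$ and $\langle\nabla g\rangle=0$, we have $\langle\nabla f\wedge\nabla u\rangle=\langle\nabla g\wedge\nabla u\rangle=0$. By \eqref{wedge},
\[
\sigma=\langle\nabla f\cdot a\nabla u\rangle=\big\langle s\,\nabla f\cdot\nabla u+(Y\nabla f-\nabla g)\wedge\nabla u\big\rangle\;.
\]
Recall that $\sigma=\langle s|\nabla u|^2\rangle$ and that $s\asymp1$ on $\mathcal B$. The Cauchy--Schwarz inequality gives
\[
\sigma\le C\big\langle|\nabla f|^2+|Y\nabla f-\nabla g|^2\big\rangle\;.
\]
We insert \eqref{fg} and \eqref{vol}, and use H\"older's inequality for the term containing $\Theta-\bar\Theta$. For an absolute constant $C_2$, this yields
\[
\sigma\le Ch^{-C_2\delta}\,h^{4/3}\big(h^{-2-8/3}+P^2h^4\big)\le CP^{10/13+C_2\delta}\;.
\]
Hence $\sigma/\kappa\le C\eps^{-1}P^{-3/13+C_2\delta}$. Since $P\ge\eps^{-13/3-\eta}$ and $3/13>1/5$, the right-hand side is at most $\eps^{\eta/5}$ when $\delta$ is small enough. The theorem follows from \eqref{Dsig}.
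\end{proof}

\end{document}
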